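\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\pf}{\noindent\textbf{Proof -- }}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\NP}{\mathsf N}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The two-dimensional lattice $O(3)$ model\\ is massless at $\theta=\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the $O(3)$ nonlinear sigma model on the square lattice, with
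the geometric topological term at $\theta=\pi$ and an admissibility
constraint on neighbouring spins. We prove that it is massless at every
coupling, as predicted by Haldane. The spin correlation is bounded above
and below by negative powers of the distance, uniformly in the volume.
Charge conjugation is not spontaneously broken, and the transfer operator
has no spectral gap. The proof uses a positive cluster representation in
which a pair of spins can be traded for a pair of vortices.
\end{abstract}

\section*{Introduction}

The two-dimensional $O(3)$ sigma model describes a random map from a
surface to the sphere $S^2$. Such a map has a degree $Q$, and its weight
can be multiplied by $e^{i\theta Q}$. This factor is invisible in
perturbation theory. Nevertheless, Haldane's work on spin chains
\cite{Haldane} led to the conjecture that the model is massive at
$\theta=0$ and massless at $\theta=\pi$. The second half of this conjecture
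is supported by the arguments of Affleck and Haldane
\cite{Affleck,AffleckHaldane} and of Shankar and Read \cite{ShankarRead}, by
the scattering theory of A.~and Al.~Zamolodchikov \cite{ZZ}, and by
simulations \cite{BPW,BNPW}. At $\theta=0$, exponential decay for the
standard lattice action has recently been proved by OpenAI \cite{OpenAIOn}
and by Ding, Huang and Yang \cite{DHY}; see also \cite{Li}. At $\theta=\pi$
we know of no proof of masslessness for any lattice version of the model.
The theorems on quantum spin chains \cite{LSM,AffleckLieb,OpenAIgap} do not
apply, since the passage from a chain to the sigma model is an uncontrolled
approximation.

There are two difficulties. First, the weight $(-1)^Q$ is not positive.
Second, the general arguments available in the physics literature (see for
instance \cite{XuLudwig}) lead only to an alternative: either the model is
massless, or it has two massive vacua exchanged by charge conjugation. The
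second case is expected to occur for some discretizations at strong
coupling \cite{Seiberg}, so symmetry alone cannot exclude it.

The purpose of this paper is to prove masslessness for the following
lattice model. The charge $Q$ is that of Berg and L\"uscher
\cite{BergLuscher}. Neighbouring spins interact through the standard
action, at any inverse coupling $\beta>0$, and the angle between them is
required to be less than some $\delta\le\pi/2$. This admissibility
constraint separates the topological sectors. Constraints of this kind are
used in the simulations \cite{BPW,BGPW,BNPW}. We show (Theorem
\ref{main}) that at $\theta=\pi$
$$c\,|x|^{-\gamma_1}\le\av{n_0\cdot n_x}\le C\,|x|^{-\gamma_2}$$
with positive constants independent of the volume. The same holds for any
bounded weight which decreases strictly with the angle up to $\delta$. We
also show that charge conjugation is unbroken (Theorem \ref{CP}) and that
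the transfer operator is gapless (Corollary \ref{gapless}).

The constraint is essential to the proof, and we do not treat the
unconstrained action. Nor do we extend the results at $\theta=0$ quoted
above to the constrained one. Our exponents depend on the action, whereas
the predicted decay is $|x|^{-1}$ up to a logarithmic factor.

The mechanism is the following. Bietenholz, Pochinsky and Wiese \cite{BPW}
found, on the triangular lattice, that summing over the signs of the
vertical components of the spins removes the sign $(-1)^Q$. Their
representation was used to simulate the spin correlation in
\cite{Brechtefeld}. Suppose now that the spins around $0$ and around $x$
point to poles of the sphere, with signs $\sigma_0$ and $\sigma_x$. Rotate
all spins about the vertical axis, by an angle which has a vortex at $0$
and an antivortex at $x$. This multiplies $(-1)^Q$ by $\sigma_0\sigma_x$.
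The spin correlation is therefore bounded below by the weight of a vortex
pair in a positive measure, and in two dimensions the cost of such a pair
is only logarithmic. That the staggered magnetization behaves as a vortex
operator is familiar in the meron picture of the model \cite{Affleck}. We
turn this into an inequality.

In the first section we define the model and compute the effect of a vortex
pair on the charge. In the second, we establish the positive representation
on the square lattice. The third section deals with the hard constraint. We
split each weight into a smooth part and a sparse remainder, as Ioffe,
Shlosman and Velenik \cite{ISV} do for singular interactions. We control
the remainder by reflection positivity, as Mi{\l}o\'s and Peled
\cite{MilosPeled} do for nearly saturated constraints; see also
\cite{Richthammer}. The fourth section contains the two bounds. The upper
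one is of McBryan--Spencer type \cite{McBS}. The lower one uses Pfister's
device of two opposite deformations \cite{Pfister}, and is related to the
use of Jensen's inequality by Fr\"ohlich and Spencer \cite{FS}. In the last
section we draw the consequences for the vacuum.

\section{The model}

Let $L\ge4$ be even. The lattice $\Z^2$ divides the torus $\R^2/L\Z^2$ into
square plaquettes. We denote the set of vertices by $V$, the set of edges
by $E$, and the distance from $x$ to $0$ in the torus by $|x|$. Let $d$ be
the geodesic distance on $S^2$, let $\NP=(0,0,1)$, and let $\rho_t$ be the
rotation by the angle $t$ about the vertical axis.

\subsection{Admissible configurations}

\begin{definition}
Let $0<\delta\le\pi/2$. A {\sl weight of range $\delta$} is a function
$F:[0,\pi]\to[0,1]$ which is strictly decreasing on $[0,\delta)$ and
vanishes on $[\delta,\pi]$. A configuration $n\in(S^2)^V$ is {\sl
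admissible} if $d(n_u,n_v)<\delta$ for every edge $uv$.
\end{definition}

The main example is $F(s)=e^{\beta(\cos s-1)}\one_{s<\delta}$ with
$\beta>0$. We fix a weight $F$ for the whole paper. The letters $c$ and $C$
denote positive constants which may depend on $F$, but never on $L$ or $x$.

Let $n$ be admissible. Adjacent spins have a positive scalar product, so
each of the four spins of a plaquette has a positive scalar product with
their sum. Hence their convex hull does not contain the origin. Bilinear
interpolation followed by radial projection thus defines a continuous map
$\Phi_n$ from the torus to $S^2$, which is smooth on each plaquette. The
{\it topological charge} is
$$Q(n)=\deg\Phi_n=\sum_pq_p(n),$$
where $4\pi q_p$ is the signed area of the image of the plaquette $p$. This
image lies in an open hemisphere and has geodesic sides, so $q_p$ is the
charge density of \cite{BergLuscher}. We set $q_p=0$ when the spins of $p$
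violate the constraint.

The function $Q$ is locally constant on the set of admissible
configurations. For $g\in O(3)$ one has $q_p(gn)=\det(g)\,q_p(n)$. A
reflection of the lattice also changes the sign of $q_p$.

\subsection{The state at $\theta=\pi$}

Let $dn$ be the uniform probability measure on $(S^2)^V$. For a bounded
function $O$, set
$$\av O=\frac1Z\int O(n)\,(-1)^{Q(n)}\prod_{uv\in E}F(d(n_u,n_v))\,dn,$$
where $Z$ is such that $\av1=1$. We shall see in Proposition
\ref{representation} that $Z>0$. This functional is invariant under $O(3)$
and under the symmetries of the lattice. We are interested in
$$G(x)=\av{n_0\cdot n_x}.$$

\subsection{The charge of a vortex pair}

Let $p_0$ and $p_1$ be disjoint plaquettes. By a {\it vortex pair} we mean
a function $\alpha:V\to\R/2\pi\Z$ together with an antisymmetric real
function $a$ on oriented edges, with the following properties. One has
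$a_{uv}=\alpha(v)-\alpha(u)$ modulo $2\pi$. The sum of $a$ around $p_0$ is
$\pm2\pi$, its sum around $p_1$ is the opposite, and its sum around any
other plaquette is $0$.

\begin{lemma}\label{vortex}
Let $(\alpha,a)$ be a vortex pair. Let $n$ be a configuration equal to
$\varsigma_i\NP$ at the four corners of $p_i$, where
$\varsigma_0,\varsigma_1\in\{\pm1\}$. Assume that
$d(n_u,\rho_{sa_{uv}}n_v)<\delta$ for all edges $uv$ and all $s\in[0,1]$.
Then the configuration $n'_v=\rho_{\alpha(v)}n_v$ is admissible and
$$(-1)^{Q(n')}=\varsigma_0\varsigma_1\,(-1)^{Q(n)}.$$
\end{lemma}

\pf On a plaquette other than $p_0$ and $p_1$, lift $\alpha$ to a real
function $\hat\alpha$ on the corners, with increments $a$, and extend
$\hat\alpha$ bilinearly. For $s\in[0,1]$, the four spins
$\rho_{s\hat\alpha(v)}n_v$ satisfy the constraint. Let $\Phi^s(z)$ be the
image under $\rho_{(1-s)\hat\alpha(z)}$ of their interpolation at the point
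$z$. Interpolation commutes with rotations, so $\Phi^s$ does not change if
a multiple of $2\pi$ is added to $\hat\alpha$. The maps defined on adjacent
plaquettes therefore agree on the common edge. Setting
$\Phi^s=\varsigma_i\NP$ on $p_i$, we get a homotopy of maps from the torus
to $S^2$. It ends at $\Phi^1=\Phi_{n'}$ and starts at
$\Phi^0=\rho_{\hat\alpha}\Phi_n$.

In cylindrical coordinates, the area form of $S^2$ is the wedge product of
the differentials of the longitude and of the height. Outside $p_0\cup
p_1$, its pull-backs by $\Phi^0$ and by $\Phi_n$ thus differ by $\pm
d(\Phi_n^{3}\,d\hat\alpha)$, where $\Phi_n^3$ is the third coordinate.
Stokes' formula gives $4\pi(Q(n')-Q(n))=\pm2\pi(\varsigma_0-\varsigma_1)$.
\qed

\section{A positive measure}

\subsection{Clusters and merons}

Let $H$ be the open upper hemisphere, and let $\bar m$ be the mirror image
of $m\in H$ in the equatorial plane. Outside a null set, a configuration
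can be written uniquely as $n=m^\sigma$, with $m\in H^V$ and
$\sigma\in\{\pm1\}^V$. Here $n_v=m_v$ if $\sigma_v=1$ and $n_v=\bar m_v$ if
$\sigma_v=-1$. We write $r_v>0$ for the third coordinate of $m_v$, so that
the third coordinate of $n_v$ is $\sigma_vr_v$. We write $dm$ for the
uniform probability measure on $H^V$.

Following Wolff \cite{Wolff}, define on $H\times H$
$$g_0(m,m')=F(d(m,\bar m')),\qquad g_1(m,m')=F(d(m,m'))-F(d(m,\bar m')).$$
Since $d(m,m')<d(m,\bar m')$, these functions take their values in $[0,1]$.
They are positive exactly on the open sets
$$U_0=\{d(m,\bar m')<\delta\}\quad\hbox{and}\quad U_1=\{d(m,m')<\delta\}$$
respectively, and $U_0\subset U_1$. Moreover,
\begin{equation}\label{FK}
F(d(n_u,n_v))=g_0(m_u,m_v)+\one_{\sigma_u=\sigma_v}\,g_1(m_u,m_v).
\end{equation}

Let $\omega\in\{0,1\}^E$. An edge $e$ is {\it open} if $\omega_e=1$ and
{\it closed} otherwise. The {\it clusters} of $\omega$ are the connected
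components of the graph of open edges, isolated vertices included. Their
number is $k(\omega)$. We say that $m$ and $\omega$ are {\it compatible} if
$(m_u,m_v)\in U_{\omega_e}$ for every edge $e=uv$. In that case $m^\sigma$
is admissible for every $\sigma$ which is constant on clusters.

The next lemma is the analogue for the square lattice of the observation
made in \cite{BPW}.

\begin{lemma}\label{merons}
Let $m$ and $\omega$ be compatible. There is a unique set $\M(m,\omega)$ of
clusters such that, for every $\sigma$ constant on clusters,
$$(-1)^{Q(m^\sigma)}=\prod_{\mathcal C\in\M(m,\omega)}\sigma_{\mathcal C}.$$
It has even cardinality and is locally constant in $m$.
\end{lemma}

\pf Uniqueness is clear. Compatibility is an open condition and $Q$ is
locally constant. This will give the last assertion, and it allows us to
perturb $m$. We may thus assume that, for each edge $uv$, the segment
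joining the horizontal projections of $m_u$ and $m_v$ avoids the origin.
For a plaquette $p$, let $\nu_p$ be the winding number about the origin of
the polygon formed by its four segments. It does not depend on $\sigma$,
and $\sum_p\nu_p=0$.

If $\nu_p\neq0$, the convex hull of the four spins of $p$ meets the
vertical axis. It avoids the origin, so it meets only one of the two
half-axes. Let $s_p(\sigma)=\pm1$ be the sign of this half-axis. If the
hull of a plaquette meets the positive half-axis, the preimages of $\NP$ in
that plaquette are the zeros of the horizontal part of the bilinear
interpolation, and their total index is $\nu_p$. Otherwise there are no
preimages. Hence
\begin{equation}\label{degree}
Q(m^\sigma)=\sum_{p:\,\nu_p\ne0}\nu_p\,\one_{s_p(\sigma)=1}.
\end{equation}

Fix $p$ with $\nu_p\neq0$. The four edges of $p$ which are open divide its
corners into classes, and $s_p$ is defined for all choices of one sign per
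class. It is an odd function of these signs, equal to $1$ when they are all
$1$.

Suppose that a corner $v$ forms a class by itself, so that both its edges
in $p$ are closed. Then $m_v$ and $\bar m_v$ both lie in the open caps of
radius $\delta$ centred at the spins of the two adjacent corners. These
caps are geodesically convex, because $\delta\le\pi/2$. We can therefore
move the spin at $v$ from $m_v$ to $\bar m_v$ along its meridian without
violating the constraint in $p$. This motion multiplies its horizontal
projection by a positive factor, so $\nu_p$ is unchanged. The hull keeps
meeting the axis and avoiding the origin, so $s_p$ is unchanged too. Thus
$s_p$ does not depend on $\sigma_v$.

At most two classes have more than one element. An odd function of at most
two signs, equal to $1$ when they are all $1$, is one of these signs. So
$s_p(\sigma)=\sigma_{v(p)}$ for some corner $v(p)$. The number of
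plaquettes with $\nu_p$ odd is even, and (\ref{degree}) gives
$$(-1)^{Q(m^\sigma)}=\prod_{p:\,\nu_p\ {\rm odd}}(-\sigma_{v(p)})
=\prod_{p:\,\nu_p\ {\rm odd}}\sigma_{v(p)}.$$
We take for $\M(m,\omega)$ the set of clusters which contain $v(p)$ for an
odd number of these plaquettes. \qed

The elements of $\M(m,\omega)$ are called {\it merons}. From now on, any
condition on $\M(m,\omega)$ includes the requirement that $m$ and $\omega$
be compatible.

\subsection{The representation}

For $A\subset V$, set $\sigma_A=\prod_{v\in A}\sigma_v$, and let
$\partial_\omega A$ be the set of clusters which contain an odd number of
points of $A$. Set $Z'=2^{|V|}Z$.

\begin{proposition}\label{representation}
There is $\kappa\in(0,1]$, depending only on $F$, such that
$Z\ge\kappa^{L^2}$. For $A\subset V$ and every bounded function $Y$ of $m$,
\begin{equation}\label{rep}
\av{Y\sigma_A}=\frac1{Z'}\sum_\omega2^{k(\omega)}\int
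Y\;\one_{\M(m,\omega)=\partial_\omega A}\prod_{e=uv}g_{\omega_e}(m_u,m_v)\,dm .
\end{equation}
In particular, $\av{Y\sigma_A}\ge0$ if $Y\geq0$.
\end{proposition}

\pf Expand the product of the weights (\ref{FK}), and sum over the signs of
the clusters using Lemma \ref{merons}. This gives (\ref{rep}) multiplied by
$Z'$. To bound $Z$, take $Y=1$ and $A=\varnothing$. Keep only the term
where all edges are open and all $m_v$ are within $\delta/4$ of $\NP$.
There is then a single cluster, which is not a meron by parity, and
$g_1\ge F(\delta/2)>0$ on each edge. \qed

By $O(3)$ invariance,
\begin{equation}\label{Gvertical}
G(x)=3\av{r_0r_x\,\sigma_0\sigma_x}\ge0 .
\end{equation}

\subsection{Opening edges}

For $S\subset E$ and $0<\eta<\delta$, let $\N(S,\eta)$ be the set of $m$
such that
$$r_u\geq\eta,\quad r_v\ge\eta\quad\hbox{and}\quad d(m_u,m_v)\le\delta-\eta
\qquad\hbox{for all }uv\in S.$$

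\begin{lemma}\label{opening}
1. There is $c(\eta)>0$ such that $g_1(m_u,m_v)\ge c(\eta)$ for all
$m\in\N(S,\eta)$ and $uv\in S$.

\noindent 2. Assume that $\sigma_A=\sigma_{A'}$ whenever $\sigma$ is
constant along each edge of $S$. Then
$$\av{\sigma_A\one_{\N(S,\eta)}}\le
\big(4/c(\eta)\big)^{|S|}\av{\sigma_{A'}\one_{\N(S,\eta)}}.$$
\end{lemma}

\pf 1. Let $s=d(m_u,m_v)$ and $\bar s=d(m_u,\bar m_v)$. Then $\bar s-s\ge
\cos s-\cos\bar s=2r_ur_v\ge2\eta^2$. With $t=\min(\eta^2,\eta/2)$, the
interval $[s,\bar s]$ contains an interval $[jt,(j+1)t]$, where $j\geq 0$
is an integer and $jt<\delta$. There are finitely many such intervals, and
$F(jt)>F((j+1)t)$ for each of them.

2. In (\ref{rep}), replace $\omega$ by the configuration $\omega'$ obtained
by opening all edges of $S$. This map is at most $2^{|S|}$-to-one, and
$k(\omega')\ge k(\omega)-|S|$. The product of the weights is multiplied by
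at least $c(\eta)^{|S|}$. If $\M(m,\omega)=\partial_\omega A$, then
$(-1)^{Q(m^\sigma)}=\sigma_A=\sigma_{A'}$ for every $\sigma$ constant on
the clusters of $\omega'$. Hence $\M(m,\omega')=\partial_{\omega'}A'$. \qed

\section{Rigid edges}

We are going to rotate the spins by slowly varying angles. The weights
$g_0$ and $g_1$ are not smooth and may vanish, so we first set aside a
sparse set of edges which will not be strained.

\subsection{Splitting the weights}

\begin{lemma}\label{smooth}
Let $\varepsilon>0$ and $i\in\{0,1\}$. There is a smooth function
$\psi_i:H\times H\to[0,1]$, with compact support in $U_i$, such that
$\psi_i^8\le g_i$ and $\iint(g_i-\psi_i^8)\,dm\,dm'\le\varepsilon$. It can
be chosen symmetric and invariant under the diagonal action of the
rotations $\rho_t$.
\end{lemma}

\pf Since $F$ is monotone, $g_i^{1/8}$ is bounded and continuous almost
everywhere, hence Riemann integrable. It can therefore be approximated from
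below, within $\varepsilon/8$ in $L^1$, by a non-negative smooth function
with compact support in $U_i$. Average this function over the rotations and
the exchange of the two variables. Both operations preserve $g_i$ and
$U_i$. Finally, use $s^8-t^8\le8(s-t)$ for $0\le t\le s\le1$. \qed

We give each edge $e=uv$ a {\it label} $\lambda_e=(\omega_e,b_e)
\in\{0,1\}^2$. The edge is {\it flexible} if $b_e=0$ and {\it rigid} if
$b_e=1$. Write $\psi_e=\psi_{\omega_e}(m_u,m_v)$ and set
$$w_e=\begin{cases}\psi_e^8&\hbox{if $e$ is flexible,}\\
g_{\omega_e}(m_u,m_v)-\psi_e^8&\hbox{if $e$ is rigid,}\end{cases}
\qquad W_e=w_e\,\one_{\{\omega_e=0\ {\rm or}\ \sigma_u=\sigma_v\}}.$$
By (\ref{FK}), $\sum_{\lambda_e}W_e=F(d(n_u,n_v))$. We extend $\av\cdot$ to
functions of $(n,\lambda)$ by using the weight $(-1)^Q\prod_eW_e$. Formula
(\ref{rep}) remains true for functions $Y$ of $(m,\lambda)$, with a sum
over $\lambda$ and with $w_e$ in place of $g_{\omega_e}$. In particular,
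$\av Y=\EE[Y]$ for such functions, where $\EE$ is the expectation under the
probability measure
\begin{equation}\label{P}
\PP(dm,\lambda)=\frac1{Z'}\,2^{k(\omega)}\,\Psi_\lambda(m)\,dm,\qquad
\Psi_\lambda(m)=\one_{\M(m,\omega)=\varnothing}\prod_ew_e .
\end{equation}

\subsection{The chessboard estimate}

Let $\vartheta$ be the reflection of the torus in a horizontal or vertical
line of the lattice. It fixes two lines, which cut the torus into two
halves. Let $\Omega$ be the product of $\exp(i\pi\sum q_p)$ and $\prod
W_e$, taken over the plaquettes of one half and over the edges of this half
which are not on the two lines. Since reflections change the sign of $q_p$,
the full weight is $\Omega\,\overline{\vartheta\Omega}$ times a
non-negative function of the variables on the two lines. Fixing these
variables, we see that
\begin{equation}\label{RP}
\av{Y\cdot\vartheta Y}\ge0
\end{equation}
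for every bounded real function $Y$ of the variables of one closed half.

We apply in both coordinate directions the abstract chessboard estimate of
Fr\"ohlich, Israel, Lieb and Simon \cite[Theorem 4.1]{FILS}. This result
holds for multilinear functionals. It requires only the lattice symmetries
and the Cauchy--Schwarz inequality implied by (\ref{RP}), and not the
positivity of the measure. It states that, if $Y_p$ is for each plaquette
$p$ a bounded real function of the spins and labels of $p$, then
\begin{equation}\label{chess}
\Big|\Big\langle\prod_pY_p\Big\rangle\Big|\le\prod_p\av{Y_p^\sharp}^{1/L^2}.
\end{equation}
Here $Y_p^\sharp$ is the product of the $L^2$ copies of $Y_p$ obtained by
carrying it to every plaquette by successive reflections.

\begin{lemma}\label{product}
Let $S\subset E$. For each $e=uv\in S$, let $Y_e$ be a bounded real
function of $(n_u,n_v,\lambda_e)$ such that
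$\sum_{\lambda_e}Y_e^2W_e\le2$. Set
$I(Y_e)=\iint\sum_{\lambda_e}Y_e^2W_e\,dn_u\,dn_v$ and $C_0=4/\kappa$. Then
$$\Big|\Big\langle\prod_{e\in S}Y_e\Big\rangle\Big|\le
\prod_{e\in S}C_0\,I(Y_e)^{1/8}.$$
\end{lemma}

\pf Assign to each plaquette its bottom edge and its left edge. Let $Y_p$
be the product of the functions $Y_e$ assigned to $p$. If $e$ is one of
these edges, then $Y_p^\sharp$ contains a copy of $Y_e^2$ on each edge of
every second line parallel to $e$. Among these edges, $L^2/4$ are pairwise
disjoint. Bound $(-1)^Q$ by $1$ and sum over the labels. Then integrate on
these disjoint edges, and bound all other factors by their suprema. At most
$L^2$ edges carry a function, so
$$\av{Y_p^\sharp}^{1/L^2}\le2\kappa^{-1}I(Y_e)^{1/4}.$$
If two functions are assigned to $p$, take the geometric mean of the two
bounds. If only one is, use $I(Y_e)\le2$. The result follows from
(\ref{chess}). \qed

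\begin{corollary}\label{slack}
For all $A\subset V$, $S\subset E$ and $0<\eta<\delta$,
$$\av{\sigma_A}\le C_0^{|A|}\qquad\hbox{and}\qquad
\av{\sigma_A\one_{\N(S,\eta)^c}}\le C^{|A|+1}\,|S|\,\eta^{1/8}.$$
\end{corollary}

\pf Regard $\sigma_v$ as a function on the horizontal edge which starts at
$v$. It has $I\le1$. The indicator that a given edge violates the
conditions defining $\N$ has $I\le C\eta$, since the weights vanish unless
$d(m_u,m_v)<\delta$. The union bound over $S$ is legitimate by Proposition
\ref{representation}. \qed

\subsection{Rigid clusters}

The constant $C_0$ does not depend on $\varepsilon$. We now fix
$\varepsilon$ such that $C_0(2\varepsilon)^{1/8}\le1/100$, and we fix the
functions $\psi_0$ and $\psi_1$. There are then constants
$\varepsilon_0\in(0,\delta)$ and $B$ with the following properties. On the
support of $\psi_i$ one has $d(m,m')\le\delta-\varepsilon_0$. The first two
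derivatives of $t\mapsto\psi_i(m,\rho_tm')$ are bounded by $B$.

The {\it rigid clusters} are the connected components of the graph of rigid
edges, isolated vertices included. The {\it root} $v^*$ of a vertex $v$ is
the first vertex of its rigid cluster, for some fixed ordering of $V$. For
an edge $e$, let $\Gamma_e$ consist of $e$ and of the rigid edges in the
rigid clusters of its endpoints. Set $D_e=|\Gamma_e|$. Finally, let
$h_e=1/\psi_e$ if $e$ is flexible and $h_e=0$ if $e$ is rigid.

\begin{lemma}\label{moments}
One has $\PP(D_e=j)\le5^{1-j}$. For $k\in\{2,4\}$ and any edges
$e_1,\dots,e_J$,
$$\EE\Big[\prod_{i=1}^J(D_{e_i}h_{e_i})^k\;;\;
\Gamma_{e_1},\dots,\Gamma_{e_J}\hbox{ are pairwise disjoint}\Big]\le C^J .$$
\end{lemma}

\pf In Lemma \ref{product}, the indicator that an edge is rigid has $I\le
2\varepsilon$, and so contributes a factor at most $1/100$. The function
$h_e^k$ satisfies $\sum_{\lambda_e}h_e^{2k}W_e\le2$. By truncation and
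monotone convergence under $\PP$, the lemma applies to it, and it
contributes at most $2C_0$. Each edge is adjacent to six others, so at most
$17^{j-1}$ connected sets of $j$ edges contain a given edge. Both bounds
follow by summing over the possible sets $\Gamma_{e_i}$, all of whose edges
other than $e_i$ must be rigid. \qed

\section{The spin correlation}

\begin{theorem}\label{main}
Let $F$ be a weight of range $\delta\le\pi/2$. There are positive constants
$c,C,\gamma_1,\gamma_2$, depending only on $F$, such that for every even
$L$ and every vertex $x$ with $1\le|x|\le L/10$,
$$c\,|x|^{-\gamma_1}\le\av{n_0\cdot n_x}\le C\,|x|^{-\gamma_2}.$$
The upper bound holds for all $x\neq0$.
\end{theorem}

Throughout this section we write $R=|x|$.

\subsection{The upper bound}

Let $Y=(n_0^1+in_0^2)(n_x^1-in_x^2)$, where the superscripts denote
coordinates. This is a function of $m$, and $G(x)=\frac32\,{\rm
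Re}\,\EE[Y]$ by $O(3)$ invariance. In particular $G\le3/2$, and we may
assume that $R$ is large.

Let $\A$ be the event that $D_e\le R^{1/4}$ for every edge with an endpoint
within distance $R$ of $0$. It depends only on the labels, and
$\PP(\A^c)\le C/R$ by Lemma \ref{moments}. Let $M\ge16$ be a constant to be
chosen. Set $R_j=M^j\sqrt R$, and let $J$ be the largest integer such that
$R_J\le R/2$. For $1\le j\le J$, let $f_j(v)$ be equal to $1$ for
$|v|\le2R_{j-1}$, equal to $0$ for $|v|\ge R_j/2$, and affine in $\log|v|$
in between.

Fix labels in $\A$. For $e=uv$, set $t_{j,e}=f_j(v^*)-f_j(u^*)$. This
number vanishes if $e$ is rigid. It also vanishes unless $e$ lies in the
annulus $A_j=\{\frac32R_{j-1}\le|\cdot|\le\frac34R_j\}$, and in this annulus
\begin{equation}\label{tje}
|t_{j,e}|\le\frac{C\,D_e}{|u|\log M}.
\end{equation}
Edges taken in different annuli have disjoint sets $\Gamma_e$.

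Let $X_j$ be the generator of the flow $m_v\mapsto\rho_{sf_j(v^*)}m_v$.
This flow preserves $dm$ and the weights of the rigid edges. Since
$f_j(0^*)=1$ and $f_j(x^*)=0$, we have $X_jY=iY$.

We claim that $\Psi_\lambda$ is smooth along the flow. On a given orbit we
may assume that the rigid weights are positive. At a point where every
flexible edge $e$ has its pair of spins in $U_{\omega_e}$, the indicator in
(\ref{P}) is locally constant by Lemma \ref{merons}. At any other point,
some pair lies outside the compact support of the corresponding $\psi_i$,
and $\Psi_\lambda$ vanishes nearby. This proves the claim.

Denoting by a prime the derivative with respect to a rotation of the second
spin of an edge, we thus have
$$X_j\Psi_\lambda=S_j\Psi_\lambda,\qquad
S_j=8\sum_{e\ {\rm flexible}}t_{j,e}\,(\log\psi_e)'.$$
The annuli are disjoint, so $X_iS_j=0$ for $i\ne j$. Moreover,
\begin{equation}\label{XS}
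|X_jS_j|=8\,\Big|\sum_{e\ {\rm flexible}}t_{j,e}^2\,(\log\psi_e)''\Big|
\le C\sum_et_{j,e}^2h_e^2 .
\end{equation}
We integrate by parts along $X_1,\dots,X_J$, for fixed labels. The factors
$\psi_e^8$ absorb the negative powers of $\psi_e$ which appear. We obtain
$$\EE[Y;\A]=i^J\,\EE\Big[Y\prod_jS_j;\A\Big]\quad\hbox{and}\quad
\EE\Big[\prod_jS_j^2;\A\Big]=\EE\Big[\prod_j(-X_jS_j);\A\Big].$$
Now $\sum_{u\in A_j}|u|^{-2}\le C\log M$. The Cauchy--Schwarz inequality,
(\ref{tje}), (\ref{XS}) and Lemma \ref{moments} therefore give
$$|\EE[Y;\A]|^2\le(C/\log M)^J,$$
where $C$ does not depend on $M$. Choose $M$ such that $C/\log M\le
e^{-2}$. Then $G(x)\le\frac32(e^{-J}+C/R)\le CR^{-1/(2\log M)}$. This is
the upper bound of Theorem \ref{main}.

\subsection{A vortex pair adapted to the rigid edges}

We turn to the lower bound. Let $K$ be a large constant, to be chosen in
terms of $F$ only. In this subsection, $10K\le R\le L/10$.

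Let $p_0$ and $p_1$ be the plaquettes whose lower left corners are $0$ and
$x$. Let $z_0$ and $z_1$ be their centres, seen as complex numbers. We
write $\ell(z)$ for the distance from $z$ to $\{z_0,z_1\}$, and
$\ell_e=\min(\ell(u),\ell(v))$ for $e=uv$. The {\it core} consists of
$$\Lambda=\{v:\ell(v)\le4K\}\qquad\hbox{and}\qquad
E_\Lambda=\{e:\ell_e\le4K\}.$$
Both sets have at most $CK^2$ elements. The edges outside $E_\Lambda$ have
no endpoint in $\Lambda$.

Consider $\arg\frac{z-z_0}{z-z_1}$. For $|z-z_0|\ge2R$ it has a real
determination bounded by $\pi/6$. Multiply this determination by a smooth
cut-off which goes from $1$ to $0$ between the radii $2R$ and $3R$. We get
a smooth function $\Theta$ on the torus minus $\{z_0,z_1\}$, with values in
$\R/2\pi\Z$. It has winding numbers $1$ and $-1$ around $z_0$ and $z_1$, it
vanishes where $\ell\ge3R$, and $|\nabla\Theta|\le C/\ell$.

Given the labels, choose for each $v$ a path of rigid edges from $v$ to
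$v^*$. Let $\xi(v)$ be the integral of $d\Theta$ along this path. Then
$$\alpha(v)=\Theta(v^*),\qquad a_{uv}=\int_{uv}d\Theta+\xi(v)-\xi(u)$$
define a vortex pair, which depends only on the labels.

Let $\G$ be the set of $(m,\lambda)$ such that $\Psi_\lambda(m)>0$ and the
following conditions hold.
\begin{itemize}
\item[(G1)] $D_e\le\sqrt{K+\ell_e}$ whenever $\ell_e\le4R$.
\item[(G2)] $D_eh_e\le\ell_e^{3/4}$ whenever $K\le\ell_e\le4R$.
\item[(G3)] $\sum_{K\le\ell_e\le4R}(D_eh_e/\ell_e)^2\le C_1\log R$.
\item[(G4)] $m\in\N(E_\Lambda,\eta)$.
\end{itemize}
By Lemma \ref{moments}, the probability that (G1) fails tends to $0$ as
$K\to\infty$, uniformly in $R$ and $L$. By the fourth moment bound, (G2)
fails with probability at most $C\sum_{\ell_e\ge K}\ell_e^{-3}\le C/K$. The
sum in (G3) has expectation at most $C\log R$. Given $K$, Corollary
\ref{slack} makes (G4) as likely as we wish when $\eta$ is small. So, for
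each large $K$, we can fix $C_1$ and $\eta$ in such a way that
\begin{equation}\label{half}
\PP(\G)\ge1/2 .
\end{equation}

\begin{lemma}\label{small}
If $K$ is large enough, the following hold on $\G$. One has $a_e=0$ if
$\ell_e>4R$, and also if $e$ is rigid and $\ell_e\ge K$. If $e$ is flexible
and $\ell_e\ge K$, then
$$|a_e|\le\varepsilon_0/4\qquad\hbox{and}\qquad B|a_e|\le\psi_e/2 .$$
Finally, $\sum_{\ell_e\ge K}a_e^2h_e^2\le C\log R$.
\end{lemma}

\pf By (G1), a rigid cluster which meets $\{\ell\le3R+1\}$ has fewer than
$R-1$ edges. So, if $\ell_e>4R$, the set $\Gamma_e$ lies in the region
where $\Theta$ vanishes, and $a_e=0$.

Let $e=uv$ with $K\le\ell_e\le4R$. By (G1), $\Gamma_e$ lies in the disc of
radius $\ell_e/2$ centred at $u$. On this disc $\Theta$ has a real
determination, and $a_e$ is its increment from $u^*$ to $v^*$. Hence
$a_e=0$ if $e$ is rigid, and $|a_e|\le CD_e/\ell_e$ in all cases. By (G2),
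$|a_e|h_e\le CK^{-1/4}$, and $h_e\ge1$ on flexible edges. This gives the
two inequalities. The last assertion follows from (G3). \qed

Lemma \ref{vortex} requires the spins of $p_0$ and $p_1$ to be at the
poles. We achieve this by contracting the hemisphere. For $t\in[0,1]$, let
$\chi_t:H\to H$ multiply the distance to $\NP$ by $1-t$ and preserve the
longitude. The hemisphere is geodesically convex and the sine is increasing
on $[0,\pi/2]$, so $\chi_t$ is $1$-Lipschitz. It does not decrease the
third coordinate, and $d(\chi_tm,\chi_{t'}m)\le\frac\pi2|t-t'|$.

Let $\tau(v)$ be equal to $1$ if $\ell(v^*)\le2K$, equal to $0$ if
$\ell(v^*)\ge3K$, and affine in $\ell(v^*)$ in between. By (G1), $D_e\le
3\sqrt K$ on $E_\Lambda$. For large $K$ it follows that, on $\G$,
\begin{equation}\label{tau}
\tau=1\hbox{ on }\{\ell\le K+1\},\qquad\tau=0\hbox{ outside }\Lambda,\qquad
\tfrac\pi2|\tau(u)-\tau(v)|\le\varepsilon_0/4\hbox{ for }uv\in E .
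\end{equation}
Moreover, $\tau$ is constant on rigid clusters. We now fix $K$, and then
$C_1$ and $\eta$. For $(m,\lambda)\in\G$, define
$$\tilde m_v=\chi_{\tau(v)}m_v,\qquad
m^\pm_v=\rho_{\pm\alpha(v)}\tilde m_v ,$$
and let $\omega'$ be obtained from $\omega$ by opening all edges of
$E_\Lambda$.

\begin{proposition}\label{insertion}
Let $(m,\lambda)\in\G$ and $\eta'=\min(\eta,\varepsilon_0/2)$. Let $m'$ be
equal to $m^\pm$ outside $\Lambda$, and such that
$d(m'_v,m^\pm_v)\le\eta'/4$ for $v\in\Lambda$. Then
$$m'\in\N(E_\Lambda,\eta'/2)\qquad\hbox{and}\qquad
\M(m',\omega')=\partial_{\omega'}\{0,x\}.$$
Moreover, for some constant $\gamma_1>0$,
\begin{equation}\label{cost}
\prod_{e\notin E_\Lambda}w_e(m^+)\,w_e(m^-)\ge
R^{-2\gamma_1}\prod_{e\notin E_\Lambda}w_e(m)^2 .
\end{equation}
\end{proposition}

\pf Let $\sigma$ be constant on the clusters of $\omega'$. It is then
constant on those of $\omega$. Since $\M(m,\omega)=\varnothing$, the charge
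$Q(m^\sigma)$ is even.

Consider first the path $t\mapsto(\chi_{t\tau(v)}m_v)_v$ from $m$ to
$\tilde m$. It affects only the edges of $E_\Lambda$, which are open in
$\omega'$. On a rigid edge, the distance between the two spins does not
increase, and so stays at most $\delta-\eta$. On a flexible edge it stays
at most $\delta-3\varepsilon_0/4$, by (\ref{tau}). The whole path is thus
compatible with $\omega'$, and $Q(\tilde m^\sigma)$ is even.

Next we check that $(\tilde m_u,\rho_{sa_e}\tilde m_v)\in U_{\omega'_e}$
for all $e=uv$ and $s\in[-1,1]$. There are four cases, in the last three of
which we use Lemma \ref{small}.
\begin{itemize}
\item If $\ell_e<K$, then $e$ is open in $\omega'$ and both spins are equal
to $\NP$.
\item If $\ell_e\ge K$ and $e$ is rigid, then $a_e=0$.
\item If $\ell_e\ge K$ and $e\in E_\Lambda$ is flexible, the distance
between the two spins is at most $\delta-\varepsilon_0/2$.
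\item If $e\notin E_\Lambda$ is flexible, then $\tilde m=m$ at $u$ and $v$,
and
\begin{equation}\label{stay}
\psi_{\omega_e}(m_u,\rho_{sa_e}m_v)\ge\psi_e-B|a_e|\ge\psi_e/2>0 .
\end{equation}
\end{itemize}
The configuration $\tilde m^\sigma$ equals $\sigma_0\NP$ on $p_0$ and
$\sigma_x\NP$ on $p_1$. Lemma \ref{vortex}, applied to the vortex pair
$(\pm\alpha,\pm a)$, gives
$$(-1)^{Q((m^\pm)^\sigma)}=\sigma_0\sigma_x .$$
This says that $\M(m^\pm,\omega')=\partial_{\omega'}\{0,x\}$.

The estimates above also show that $m^\pm\in\N(E_\Lambda,\eta')$. The
configurations $m'$ of the statement therefore lie in
$\N(E_\Lambda,\eta'/2)$. They form a connected set which contains $m^\pm$,
and they are all compatible with $\omega'$. So they have the same merons as
$m^\pm$.

Finally, let $e\notin E_\Lambda$. If $e$ is rigid, then
$w_e(m^\pm)=w_e(m)$. If it is flexible, (\ref{stay}) shows that the second
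derivative of $s\mapsto8\log\psi_{\omega_e}(m_u,\rho_{sa_e}m_v)$ is bounded
on $[-1,1]$ by $Ca_e^2h_e^2$. Hence $w_e(m^+)w_e(m^-)\ge
w_e(m)^2\exp(-Ca_e^2h_e^2)$. The last assertion of Lemma \ref{small} gives
(\ref{cost}). \qed

\subsection{The lower bound}

Assume first that $R\le10K$. Let $S$ be a shortest lattice path from $0$ to
$x$. By Corollary \ref{slack}, there is a constant $\eta_1>0$ such that
$\PP(\N(S,\eta_1))\ge1/2$. By (\ref{Gvertical}) and Lemma \ref{opening},
with $A=\varnothing$ and $A'=\{0,x\}$,
$$G(x)\ge3\eta_1^2\av{\sigma_0\sigma_x\one_{\N(S,\eta_1)}}\ge c .$$

Assume now that $10K\le R\le L/10$. Let $\omega'$ be open on $E_\Lambda$.
For $y\in H^{V\setminus\Lambda}$, define
$$\mathcal I_{\omega'}(y)=\int r'_0r'_x\;
\one_{\M(m',\omega')=\partial_{\omega'}\{0,x\}}
\prod_{uv\in E_\Lambda}g_1(m'_u,m'_v)\prod_{v\in\Lambda}dm'_v ,$$
where $m'=y$ outside $\Lambda$. By Proposition \ref{insertion} and the
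first part of Lemma \ref{opening}, there is a constant $c>0$ such that
\begin{equation}\label{fill}
\mathcal I_{\omega'}\big(m^\pm|_{V\setminus\Lambda}\big)\ge c
\qquad\hbox{for all }(m,\lambda)\in\G .
\end{equation}

Write (\ref{Gvertical}) by means of (\ref{rep}). Keep only the terms in
which all edges of $E_\Lambda$ are open, and split the weights of the other
edges according to their labels. Each labelling of $E\setminus E_\Lambda$
extends in $4^{|E_\Lambda|}$ ways to a labelling $\lambda$ of $E$.
Therefore
$$\tfrac13Z'G(x)\ge4^{-|E_\Lambda|}\sum_\lambda2^{k(\omega')}\int
\mathcal I_{\omega'}(y)\prod_{e\notin E_\Lambda}w_e(y)\,dy .$$
In the term indexed by $\lambda$, the function $\alpha$ is fixed. We make
the change of variables $y_v=\rho_{\pm\alpha(v)}m_v$ for $v\notin\Lambda$,
which preserves the measure. We add a dummy integration over
$(m_v)_{v\in\Lambda}$, and restrict the integral to $\G$. On $\G$, $y$ is
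the restriction of $m^\pm$. We use (\ref{fill}), the inequality
$k(\omega')\ge k(\omega)-|E_\Lambda|$, and the fact that $w_e\le1$ on
$E_\Lambda$. This gives, for either sign,
$$G(x)\ge\frac c{Z'}\sum_\lambda2^{k(\omega)}\int\one_\G
\prod_{e\notin E_\Lambda}w_e(m^\pm)\,dm
\ge c\;\EE\Big[\one_\G\prod_{e\notin E_\Lambda}\frac{w_e(m^\pm)}{w_e(m)}\Big].$$
Average over the two signs, and bound the arithmetic mean of the two
products from below by their geometric mean. By (\ref{cost}) and
(\ref{half}),
$$G(x)\ge c\,R^{-\gamma_1}\,\PP(\G)\ge\tfrac c2\,R^{-\gamma_1}.$$
This completes the proof of Theorem \ref{main}. \qed

\section{The vacuum}

\subsection{Charge conjugation is not broken}

Charge conjugation is the symmetry $n\mapsto-n$. It changes the sign of the
charge density $q_p$, which is the usual order parameter for a first order
transition at $\theta=\pi$. The next result shows that no local observable
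which is odd under this symmetry has long-range order.

\begin{theorem}\label{CP}
Let $O$ be a bounded function of finitely many spins such that
$O(-n)=-O(n)$, and let $O_x$ be its translate by $x$. Then $\av{O\,O_x}$
tends to $0$ as $|x|\to\infty$, uniformly in $L$. In particular,
$\av{Q^2}=o(L^4)$.
\end{theorem}

\pf Decompose $O$ according to the characters of the group of diagonal sign
matrices in $O(3)$. By invariance, distinct components are uncorrelated.
Each non-zero component is odd under the reflection of at least one
coordinate. After a permutation of the coordinates, we may thus assume that
$O(m^\sigma)$ is odd in $\sigma$.

Let $\Delta$ be a box which contains $0$ and the spins on which $O$
depends. Then $O=\sum_AO_A(m)\sigma_A$, where $A$ runs over the subsets of
$\Delta$ of odd cardinality and $|O_A|\le\|O\|_\infty$. For large $|x|$,
Proposition \ref{representation} gives
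$$|\av{O\,O_x}|\le\|O\|_\infty^2\sum_{A,A'}\av{\sigma_{A\cup(A'+x)}}.$$
Let $S$ be the set of edges of the two boxes $\Delta$ and $\Delta+x$. If
$\sigma$ is constant along these edges, then
$\sigma_{A\cup(A'+x)}=\sigma_0\sigma_x$. By Lemma \ref{opening},
(\ref{Gvertical}) and Corollary \ref{slack}, for every small $\eta$,
$$\av{\sigma_{A\cup(A'+x)}}\le C(\Delta,\eta)\,G(x)+C(\Delta)\,\eta^{1/8}.$$
We let $|x|\to\infty$, using Theorem \ref{main}, and then $\eta\to0$.

For the last assertion, take $O=q_p$ and sum over $x$. The terms with small
$|x|$ are bounded, by (\ref{local}) below. \qed

\subsection{The transfer operator has no gap}

Let $O$ be a bounded function of $j$ spins. Expanding it in the products
$\sigma_A$, and using Proposition \ref{representation} and Corollary
\ref{slack}, we find
\begin{equation}\label{local}
|\av O|\le(1+C_0)^j\,\|O\|_\infty .
\end{equation}
So every sequence of even sizes $L\to\infty$ has a subsequence along which
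$\av O$ converges for all continuous local functions. Let $\av\cdot_\infty$
be such a limit. It is translation invariant and reflection positive.

Consider the real continuous local functions of the spins in the half-plane
$\{x_1\ge0\}$, and let $\vartheta$ be the reflection in its boundary. The
form $\av{\vartheta O\cdot O'}_\infty$ defines, after quotient and
completion, the Osterwalder--Schrader Hilbert space $\mathcal H$. The
translation by $(1,0)$ is symmetric for this form. Denote it by $T$. The
Cauchy--Schwarz inequality gives
$\|TO\|\le\|O\|^{1-2^{-k}}\|T^{2^k}O\|^{2^{-k}}$, and $\|T^jO\|$ is bounded
in $j$ by (\ref{local}). Hence $T$ defines a self-adjoint contraction of
$\mathcal H$, the {\it transfer operator}.

\begin{corollary}\label{gapless}
In every infinite-volume limit, the spectrum of $T^2$ meets
$(1-\epsilon,1)$ for every $\epsilon>0$. More precisely, the spectral
measure of $T^2$ in the vector $n_0^3$ has no atom at $1$, and gives
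positive mass to each of these intervals.
\end{corollary}

\pf Let $\mu$ be this measure on $[0,1]$. For every integer $t\ge1$,
$$3\int s^t\,d\mu(s)=\av{n_0\cdot n_{(2t,0)}}_\infty .$$
The bounds of Theorem \ref{main} pass to the limit. The upper bound gives
$\mu(\{1\})=0$. If $\mu$ also vanished on $(1-\epsilon,1)$, the left-hand
side would decay exponentially, contrary to the lower bound. \qed

\end{document}
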